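# Euclidean distance is a graph distance up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct an unweighted graph of maximum degree 3 on $\mathbb Z^d$ whose graph distance differs from the Euclidean distance by at most a constant. For $d=2$ this answers a question of Benjamini, Erdős, Kleiner, Kozma, Pach and Schramm. For $d\ge 3$ it also answers a question of Burago and Ivanov, which was open even with real edge lengths. The proof combines the multiscale walls of Tsokanos's dense forests with a new operation that lets paths of different directions share edges.

## 1. Introduction

Is there a graph $G$ on $\mathbb Z^2$, with every edge of length one, such that $d_G(x,y)-\|x-y\|_2$ is bounded in absolute value? The question appears in a 1990 paper of Pach, Pollack and Spencer [PPS]. According to [PT], it was raised independently by Benjamini, Erdős, Kleiner, Kozma, Pach and Schramm; see also [B1]. The previously known results are as follows.

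- Pach, Pollack and Spencer [PPS] obtained asymptotic relative error $\epsilon$, for each fixed $\epsilon>0$. Radin and Sadun [RS] obtained relative error $o(1)$ along the edges of the pinwheel tiling.
- Cai, Chen, Du, Filtser, Pettie and Skora [C+] obtained error $O(r^{8/9})$ at distance $r$ by weighting the square grid.
- The best bound for unweighted graphs is $o(r^{5/6})$, due to Pach and Tardos [PT].
- Burago and Ivanov [BI] obtained bounded error in the plane with a *uniform graph*: one with bounded degrees and **real** edge lengths between two positive constants. They left open whether $\mathbb R^3$ admits such an approximation.
- Benjamini [B2] obtained bounded error, with unit edges, for the distances from two fixed sources.

Call a norm *regular* if its square is $C^2$ with positive definite Hessian away from the origin. The Euclidean norm is regular.

**Theorem 1.** *Let $d\ge2$ and let $\|\cdot\|$ be a regular norm on $\mathbb R^d$. There are a constant $C$ and an unweighted graph $G$ of maximum degree 3 with vertex set $\mathbb Z^d$ such that*
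$$\bigl|\,d_G(x,y)-\|x-y\|\,\bigr|\le C\qquad\text{for all }x,y\in\mathbb Z^d .$$

**Outline.** We start from Tsokanos's construction of dense forests [T]. At each scale he takes a family of parallel walls and puts a grid on each wall, so that a long transversal segment must pass near a grid point. The union over all scales and all $d$ coordinate directions has finite density, provided that a series with one term per scale converges.

We use point sets of the same form, $\ell_j\mathbb Z\times h_j\mathbb Z^{d-1}$, and join consecutive walls by edges. Following a segment through scale $j$ costs an error of order $\kappa_j=h_j^2/\ell_j$, so we want $\sum\kappa_j<\infty$. But the edges of scale $j$ have density of order $\kappa_j^{-d}$, so the density series diverges.

The new ingredient, Proposition 2, restores convergence. We reroute edges on the next finer scale and make pairs of paths with different directions share one step in every $N$. This saves a proportion of order $1/N$ of the density, while our bound on the worst shortcut grows only by a factor $1+o(1/N)$. The density series becomes $\sum_j(1-\frac1{10N})^j\kappa_j^{-d}$, and now both series can converge.

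## 2. Networks

Constants in $O(\cdot)$ depend only on $d$ and the norm, unless a subscript indicates otherwise.

### 2.1 Gain

Put $n=d-1$. Write points of $\mathbb R^d$ as $(t,y)\in\mathbb R\times\mathbb R^n$ and call $t$ the *time*. Let $|\cdot|$ be the maximum norm on $\mathbb R^n$. Cubes and boxes are axis-parallel and half-open. Put $\Omega=[-2,2]^n$ and
$$F(s)=\|(1,s)\|,\qquad B(s,z)=F(s)-F(z)-\nabla F(z)\cdot(s-z).$$
The Hessian of a regular norm at $x$ has kernel $\mathbb Rx$, so the Hessian of $F$ is positive definite. Hence there is $\mu>0$ such that, for $s,z\in\Omega$,
$$\mu|s-z|^2\le B(s,z)=O(|s-z|^2),\qquad |\nabla F(s)-\nabla F(z)|=O(|s-z|).\tag{1}$$

A *vector* $f=(t,y,w)\in\mathbb R^{d+1}$ records a displacement $(t,y)$ and a *length* $w$. If $t>0$, its *slope* is $s(f)=y/t$ and its *excess* is $r(f)=w-\|(t,y)\|$. All slopes used below lie in $\Omega$. For $z\in\Omega$, the *gain* is the linear functional
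$$g_z(t,y,w)=tF(z)+\nabla F(z)\cdot(y-tz)-w .$$
For $t>0$ we have
$$g_z(f)=-tB(s(f),z)-r(f).\tag{2}$$

We use coordinates adapted to a slope $s$:
$$[\tau,\xi,\vartheta]_s=\bigl(\tau,\ \tau s+\xi,\ \tau F(s)+\nabla F(s)\cdot\xi+\vartheta\bigr).$$
Thus $f=[t,0,r(f)]_{s(f)}$. Direct calculation gives
$$g_z([\tau,\xi,\vartheta]_s)=-\tau B(s,z)+(\nabla F(z)-\nabla F(s))\cdot\xi-\vartheta .\tag{3}$$
In particular, the third adapted coordinate is $-g_s$. For $\tau>0$,
$$[\tau,\xi,\vartheta]_s\ \text{ has slope }s+\xi/\tau\text{ and excess }\vartheta-\tau B(s+\xi/\tau,s).\tag{4}$$

### 2.2 Scales

Let $k$ be an integer, sufficiently large in terms of $d$ and the norm. Set
$$N=k^4,\quad M=k^5,\quad \delta=k^{15},\quad b=k^{16},\quad m=k^{20},$$
$$W=bM^2=\delta^2/N=k^{26},\qquad D=b^2=k^{32},\qquad R=k^{40}+k^{35}.$$
The units of time, position, slope and error at level $j\ge0$ are
$$\ell_j=R^j,\qquad h_j=m^j,\qquad \eta_j=h_j/\ell_j,\qquad \kappa_j=h_j\eta_j=\ell_j\eta_j^2=(1+k^{-5})^{-j}.$$
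Note that $\eta_{j-1}\ge m\eta_j$. Let $\varepsilon_j=1/\lceil1/\kappa_j\rceil\in[\kappa_j/2,\kappa_j]$, and put
$$L_j=\ell_j\mathbb Z\times h_j\mathbb Z^n\times\varepsilon_j\mathbb Z,\qquad V_j=h_j^n\varepsilon_j .$$
Every $L_j$ contains $(0,0,1)$, and $V_j\eta_j^n\ge\kappa_j^d/2$. The *walls* of level $j$ are the hyperplanes $t\in\ell_j\mathbb Z$.

For $U\subset\mathbb R^n\times\mathbb R$, write $[\tau,U]_s=\{[\tau,\xi,\vartheta]_s:(\xi,\vartheta)\in U\}$. This set has the same $d$-dimensional volume as $U$. Choosing first $\xi$ and then $\vartheta$ gives the following count.

**(L)** Let $U$ be a box whose first $n$ sides are multiples of $h_j$ and whose last side is a multiple of $\varepsilon_j$. Every coset of $L_j$ that contains points of time $\tau$ meets $[\tau,U]_s$ in exactly $\operatorname{vol}(U)/V_j$ points.

### 2.3 Deficit and load

A *site* is a point of $\mathbb R^{d+1}/\mathbb Z(0,0,1)$. It consists of a *position* in $\mathbb R^d$ and a *phase* in $\mathbb R/\mathbb Z$. Phases will let us make all lengths integers at the end.

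A *network* is a directed multigraph without isolated vertices, in which every vertex has a site and every edge $e$ has a vector $f_e$ of positive time. The site of the head of $e$ must equal the site of its tail plus $f_e$. Different vertices may have the same site.

Paths in networks are directed. The vector of a path is the sum of its edge vectors. The *deficit* of a network is the supremum of $g_z(\gamma)$ over all $z\in\Omega$ and all paths $\gamma$, including trivial ones. By (2), it measures how much shorter a path can be than the distance between its ends.

Given $z$, call a nontrivial path *tight* if all its nontrivial prefixes and suffixes have positive gain. Deleting prefixes and suffixes of nonpositive gain shows that, to bound the deficit, it suffices to consider tight paths.

The *load* $K(t,f)$ is the supremum, over sites $A$ of time $t$, of the number of edges that start at $A$ and have vector $f$.

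**Definition.** For $j\ge1$, a *$(j,\rho)$-network* is a network with the following properties.

- **(N1)** All sites and edge vectors belong to $L_j$. Every edge vector $f$ has time $\ell_j$ and satisfies $|s(f)|\le1+b\eta_j$ and $|r(f)|\le2D\kappa_j$.
- **(N2)** Edges with a common vertex have slopes differing by at most $b\eta_j$.
- **(N3)** The deficit is at most $D\kappa_j$.
- **(N4)** For every $t$ and every cube $Q\subset\mathbb R^n$ of side at least $\eta_{j-1}$,
$$\sum_{f:\ s(f)\in Q}K(t,f)\le\rho\,V_j\operatorname{vol}(Q).$$

## 3. Compression

Fix $j\ge2$. In this section $\ell,h,\eta,\kappa,\varepsilon,L,V$ refer to level $j$, and the same letters with primes refer to level $j-1$. Put
$$\tau_0=2N\ell',\qquad U=[0,Mh)^n\times[0,W\varepsilon').$$
Constants in $O_*(\cdot)$ may also depend on $k$ and on the degree bound $\Delta$, but not on $j$ or $\rho$.

**Proposition 2.** *Let $\mathcal N$ be a $(j,\rho)$-network with degrees at most $\Delta$. For each vertex $v$, fix the slope $s_v$ of some edge at $v$. There is a $(j-1,\rho')$-network $\mathcal N'$, with*
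$$\rho'=\Bigl(1-\frac1{10N}\Bigr)\rho+O_*\bigl((\kappa')^{-d}\bigr),$$
*that has the following properties.*

*(a) Each vertex $v$ of $\mathcal N$ is a vertex of $\mathcal N'$ of the same degree, and its new edges have slopes within $O(\delta\eta')$ of $s_v$. All other vertices have degree at most 3.*

*(b) The site of $v$ is moved by an offset $o_v\in[0,U]_{s_v}\cup[\tau_0,U]_{s_v}$.*

*(c) For each edge $e$ of $\mathcal N$ from $u$ to $v$, there is a path in $\mathcal N'$ from $u$ to $v$ with vector $f_e+o_v-o_u$.*

The proof occupies the rest of this section.

### Step 1. Moving the vertices

An offset as in (b) is *admissible* if it moves the site of $v$ into $L'$. By (L), every vertex has exactly $2\operatorname{vol}(U)/V'=O_*(1)$ admissible offsets. The estimates of this step hold for any admissible choice.

Let $o_v=[\tau,\xi,\vartheta]_{s_v}$. Since $\tau_0/\ell\le2k^{-36}$, (1) and (3) give
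$$g_z(o_v)=-\vartheta+O(bM\kappa)=O(W\kappa)\qquad\text{whenever }|z-s_v|=O(b\eta).\tag{5}$$
If $s$ is the slope of any edge at $v$, then (N2) and (5) give
$$o_v=[\tau,\tilde\xi,\tilde\vartheta]_s,\qquad|\tilde\xi-\xi|=\tau|s_v-s|\le h,\qquad\tilde\vartheta=\vartheta+O(bM\kappa).\tag{6}$$

After the move, an edge $e$ from $u$ to $v$ has vector $\varphi=f_e+o_v-o_u$. We call the moved edges *strands*. The time component of $\varphi$ lies in $[\ell/2,2\ell]$, and (4) and (6) give
$$|s(\varphi)-s(f_e)|=O(M\eta),\qquad|r(\varphi)|\le3D\kappa.\tag{7}$$
In particular $|s(\varphi)|\le1+\eta'$, and strands with a common vertex have slopes differing by at most $\eta'$.

The first and last strands of a tight path have positive gain. By (1), (2) and (7), their slopes are within $O(\sqrt D\,\eta)=O(b\eta)$ of $z$. So (5) applies at both ends of the path. The offsets at its inner vertices cancel. Therefore
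$$\text{the network of strands has deficit at most }D\kappa+O(W\kappa).\tag{8}$$

### Step 2. Choosing the offsets

The *class* of a strand is $\chi=(t,\tau_1,\tau_2)$, where $t$ is the original starting time and $\tau_1,\tau_2\in\{0,\tau_0\}$ are the time offsets of the tail and head.

**Lemma 3.** *There are admissible offsets and numbers $p(\chi,\varphi)\ge0$ such that at most $p(\chi,\varphi)$ strands of class $\chi$ and vector $\varphi$ start at any one site, and the following holds. For every $\chi$ and every cube $Q$ of side $\eta'$,*
$$\sum_{\varphi:\ s(\varphi)\in Q}p(\chi,\varphi)\le\frac\Lambda4,\qquad\text{where }\Lambda=(1+O(k^{-5}))\,\rho V'(\eta')^n+O_*(1),$$
*and this sum has $O_*(1)$ nonzero terms.*

*Proof.* By (7), only $O_*(1)$ vectors $\varphi\in L'$ with slope in $Q$ can occur. We put $p=0$ for all others.

Let $P=[0,h)^n\times[0,\varepsilon)$ and
$$U^+=[-h,(M+2)h)^n\times[-W_0,\ W\varepsilon'+W_0).$$
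By (6), we can choose $W_0=O(bM\kappa)$, a multiple of $\varepsilon'$, with the following property. Whenever $o$ is an admissible offset of time $\tau$ at an end of an edge of slope $s$,
$$o+[0,P]_s\subset[\tau,U^+]_s .$$
Since $W=bM^2$, we have $\operatorname{vol}(U^+)=(1+O(1/M))\operatorname{vol}(U)$.

*Random offsets.* First choose the offsets independently and uniformly. Fix $\chi=(t,\tau_1,\tau_2)$, a vector $\varphi$ and a site $A$. Let $Z$ be the number of strands of class $\chi$ and vector $\varphi$ that start at $A$.

Suppose that an edge with vector $f$ and slope $s$ becomes such a strand. Its tail offset $o$ lies in the coset $A-L$. Moreover, $o$ determines both the old tail site $A-o$ and the head offset $o+\varphi-f$. For the different possible $o$, the sets $o+[0,P]_s$ are disjoint, have volume $V$, and lie in
$$I(f,\varphi)=[\tau_1,U^+]_s\cap\bigl([\tau_2,U^+]_s+f-\varphi\bigr).$$
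Hence
$$\mathbb EZ\le p_0(\chi,\varphi):=\sum_fK(t,f)\,\frac{\operatorname{vol}I(f,\varphi)}{V}\Bigl(\frac{V'}{2\operatorname{vol}U}\Bigr)^2,$$
where the sum is over those $f$ with $|s(f)-s(\varphi)|=O(M\eta)$, as in (7). This bound does not depend on $A$.

By (L), each point of $[\tau_1,U^+]_s$ lies in $I(f,\varphi)$ for exactly $\operatorname{vol}(U^+)/V'$ vectors $\varphi\in L'$. So $\sum_\varphi\operatorname{vol}I(f,\varphi)=\operatorname{vol}(U^+)^2/V'$. Applying (N4) to a cube of side $\eta'+O(M\eta)$ around $Q$ gives
$$\sum_{s(\varphi)\in Q}p_0(\chi,\varphi)\le\frac14\Bigl(\frac{\operatorname{vol}U^+}{\operatorname{vol}U}\Bigr)^2\rho V'\bigl(\eta'+O(M\eta)\bigr)^n=\frac{1+O(k^{-5})}4\,\rho V'(\eta')^n .$$

*Deterministic offsets.* We now fix the offsets in two rounds, first on the even walls and then on the odd walls. Every edge has exactly one end in each round. In a given round, the *type* of a vertex $v$ consists of its site, the slope $s_v$, and the following data for each incident edge:

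- whether the edge enters or leaves $v$, and its vector;
- the slope $s_u$ of its other end $u$;
- the offset of $u$, if it has already been fixed.

Each type contains finitely many vertices, by (N4), and they all have the same admissible offsets. Distribute these offsets among them as evenly as possible.

Consider any one count $Z$. Its conditional expectation after a round is a sum over the vertices $v$ of that round. Each summand lies in $[0,\Delta]$ and depends only on $o_v$ and the type of $v$. So each type contributes at most $O_*(1)$ more than it would on average with uniform offsets.

Only $O_*(1)$ types can contribute to $Z$. Indeed, by (7) and (N1), an edge that can be counted by $Z$ has $O_*(1)$ possible vectors, and by the count above it has $O_*(1)$ possible tail sites. By (N1), (N2) and the degree bound, the remaining data in the types of its ends also have $O_*(1)$ possibilities.

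After both rounds we therefore have $Z\le p_0(\chi,\varphi)+O_*(1)$ for all counts $Z$ simultaneously. Take the right side as $p(\chi,\varphi)$. ∎

### Step 3. A step that two directions can share

For a point $X$ with time in $\ell'\mathbb Z$, let $\operatorname{rd}_s(X)$ be the unique point of $L'$ in
$$X+\bigl[0,\ [0,h')^n\times[0,\varepsilon')\bigr]_s .$$
This rounding map fixes the points of $L'$ and commutes with translations by $L'$.

Partition $\mathbb R^n$ into *cells* $Q_a=\eta'(a+[0,1)^n)$, $a\in\mathbb Z^n$. Pair $Q_a$ with $Q_{a+(\delta,0,\dots,0)}$ whenever $\lfloor a_1/\delta\rfloor$ is even. Every cell then has exactly one partner. We use only pairs that contain the slope of a strand, and these lie in $\Omega$.

Let $z_1,z_2$ be the lower corners of two paired cells. By the intermediate value theorem, there is a point $s^*$ on the segment $z_1z_2$ with $B(s^*,z_1)=B(s^*,z_2)$. This equality says that
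$$Y:=[\ell',\ell'(s^*-z_1),0]_{z_1}=[\ell',\ell'(s^*-z_2),0]_{z_2}.$$
The *shared vector* of the pair is $E=\operatorname{rd}_{z_1}(Y)$.

If $s$ lies in the cell with corner $z_i$, then (3), applied in the coordinates adapted to $z_i$, gives $g_s(Y)=O(\delta\kappa')$. Rounding changes $g_s$ by $O(\delta\kappa')$. Hence
$$E=[\ell',O(\delta h'),O(\delta\kappa')]_s\qquad\text{for every }s\text{ in either cell.}\tag{9}$$

### Step 4. Subdividing the strands

Give every strand a residue $c$ modulo $N$. Distribute the residues as evenly as possible among strands with the same starting site and the same vector.

Consider a strand with vector $\varphi$, slope $s$ and residue $c$, running from time $i_0\ell'$ to time $i_1\ell'$. Let $E$ be the shared vector of the pair containing $s$. Since $i_1-i_0\ge R/2$, (7) gives
$$\bar\varphi:=\frac{\varphi}{i_1-i_0}=[\ell',0,\vartheta]_s\qquad\text{with }|\vartheta|\le\kappa'.$$

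Call an index $i$ *special* if $i\equiv c\pmod N$ and $i_0+N\le i\le i_1-N$. For each special $i$, put $\lambda_{i+\nu}=(N-\nu)/(N-1)$ for $1\le\nu\le N$. All other $\lambda_i$ are zero. Replace the strand by a path whose vertices, relative to the starting site, are
$$X_i=\operatorname{rd}_s\bigl((i-i_0)\bar\varphi+\lambda_i(E-\bar\varphi)\bigr),\qquad i_0\le i\le i_1 .$$
We have $X_{i_0}=0$ and $X_{i_1}=\varphi$. By (9),
$$\omega_i:=X_i-(i-i_0)\bar\varphi=[0,O(\delta h'),O(\delta\kappa')]_s .\tag{10}$$

The edge from $X_i$ to $X_{i+1}$ is called *special* if $i$ is special, and *ordinary* otherwise. A special edge has vector exactly $E$, because $\lambda_i=0$, $\lambda_{i+1}=1$ and $E\in L'$. An ordinary edge has $|\lambda_{i+1}-\lambda_i|\le1/(N-1)$, so its vector is
$$[\ell',O(\delta h'/N),O(\delta\kappa'/N)]_s .\tag{11}$$
By (4), every edge has slope within $O(\delta\eta')$ of $s$ and excess $O(\delta^2\kappa')$. Let $\mathcal S$ be the resulting network.

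**Lemma 4.** *The deficit of $\mathcal S$ is at most $D\kappa'$.*

*Proof.* Suppose first that all $\omega_i$ were zero. A path consists of part of one strand, or of whole strands together with an initial and a final partial strand. Its gain would be an affine function of the fractions of the partial strands used, so the bound (8) would apply to it. Hence every path $\gamma$ in $\mathcal S$ satisfies
$$g_z(\gamma)\le D\kappa+O(W\kappa)+|g_z(\omega_{\rm start})|+|g_z(\omega_{\rm end})|.\tag{12}$$

Let $\gamma$ be tight. Let $\gamma_0$ consist of its first $N$ edges, or of all its edges if it has fewer, and let $\nu$ be the number of edges of $\gamma_0$. These edges lie on at most two strands, whose slopes differ by at most $\eta'$. Let $\psi\eta'$ be the distance from $z$ to the nearer slope. By (3) and (10), $|g_z(\omega)|=O(\delta(\psi+1))\kappa'$ at every vertex of $\gamma_0$. Therefore
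$$0<g_z(\gamma_0)/\kappa'\le\nu(1-\mu\psi^2)+O(\delta(\psi+1)).$$

If $\nu<N$, then $\gamma=\gamma_0$, and the right side is at most $N+O(\delta^2)\le D$.

If $\nu=N$, the inequality forces $\psi=O(\delta/N)$. So $|g_z(\omega_{\rm start})|=O(\delta^2/N)\kappa'=O(W\kappa)$. The same argument applies to the last $N$ edges. Now (12) gives $g_z(\gamma)\le D\kappa+O(k^{26}\kappa)$. This is at most $D\kappa'=D\kappa+k^{27}\kappa$. ∎

### Step 5. Gluing

Take a pair of cells and a site. Consider the special edges that start at this site and belong to strands with slope in one of the two cells. They all have the same vector. Match as many edges from the first cell as possible with edges from the second. Identify matched edges, tail with tail and head with head. Doing this for all pairs and sites defines $\mathcal N'$.

Special edges of $\mathcal S$ are pairwise vertex-disjoint and avoid the vertices of $\mathcal N$. Together with the estimates of Steps 1 and 4, this gives (a), (b) and (c). Slopes at a common vertex differ by $O(\delta\eta')$, and $\delta=b/k$. So the same estimates give (N1) and (N2).

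**Proof of (N3).** A path *switches* at a glued edge if it arrives along one of the two strands and leaves along the other. A path without switches lifts to $\mathcal S$, so it has gain at most $D\kappa'$ by Lemma 4. It remains to show that a tight path has no switch.

Suppose that it has one, and consider the first. The slopes of the two strands differ by at least $(\delta-1)\eta'$. So one of them is at distance $\psi\eta'$ from $z$ with $\psi\ge\delta/3$. By (3) and (11), each ordinary edge of that strand has gain at most
$$\bigl(-\mu\psi^2+O(\delta(\psi+1)/N)\bigr)\kappa'\le-\mu\delta^2\kappa'/10 .$$

If the path arrives along this strand, let $\sigma$ consist of the $N-1$ ordinary edges of the strand just before the glued edge. If the path leaves along it, let $\sigma$ consist of the $N-1$ ordinary edges just after. The inner vertices of $\sigma$ have degree 2. So the path either starts or ends inside $\sigma$, or contains all of $\sigma$.

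In the first case, the path has a prefix or suffix of negative gain. In the second case, the prefix ending with $\sigma$ consists of a path without switches followed by $\sigma$. Its gain is at most
$$\bigl(D-(N-1)\mu\delta^2/10\bigr)\kappa'<0,$$
because $N\delta^2=k^2D$. Both cases contradict tightness.

**Proof of (N4).** Fix $i$ and write $i\ell'=t+u$, with $t\in\ell\mathbb Z$ and $0\le u<\ell$. Exactly four classes of strands cover the time interval $[i\ell',(i+1)\ell']$:

- if $u\ge\tau_0$, the classes $(t,\tau_1,\tau_2)$;
- if $u<\tau_0$, the classes $(t,0,\tau_2)$ and $(t-\ell,\tau_1,\tau_0)$.

At least one of the four satisfies $i_0+N\le i\le i_1-N$. Take $(t,0,\tau_0)$ if $u\ge N\ell'$, and $(t-\ell,0,\tau_0)$ otherwise. For this class, one of the $N$ residues makes $i$ special.

The triple $(\chi,\varphi,c)$ of a strand determines the vector of its edge at time $i\ell'$. It also determines the displacement from the starting site of the strand to the tail of that edge. So at any one site, at most $p(\chi,\varphi)/N+1$ edges with this triple start. Call this number the *allowance* of the triple, ignoring triples with $p=0$.

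For a cell $Q$, let $\alpha_Q$ be the total allowance of the triples with $s(\varphi)\in Q$ whose edge at time $i\ell'$ is special. Let $\beta_Q$ be the total for which it is ordinary. Lemma 3 gives
$$\alpha_Q+\beta_Q\le\Lambda+O_*(1),\qquad\beta_Q\le\Bigl(1-\frac1{4N}\Bigr)\Lambda+O_*(1).$$
After gluing, a pair $Q,\tilde Q$ has at most $\max(\alpha_Q,\alpha_{\tilde Q})$ special edges starting at each site. So its contribution to the sum of the loads of $\mathcal N'$ at time $i\ell'$ is at most
$$\beta_Q+\beta_{\tilde Q}+\max(\alpha_Q,\alpha_{\tilde Q})\le\Bigl(2-\frac1{4N}\Bigr)\Lambda+O_*(1).$$

Let $Q^*$ be a cube of side at least $\eta_{j-2}\ge m\eta'$. A pair can contribute edges with slope in $Q^*$ only if both its cells lie within $O(\delta\eta')$ of $Q^*$. There are at most $\frac12(1+O(\delta/m))\operatorname{vol}(Q^*)/(\eta')^n$ such pairs. Since $\delta/m=k^{-5}$ and $V'(\eta')^n\ge(\kappa')^d/2$, property (N4) holds with the constant
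$$\Bigl(1-\frac1{8N}\Bigr)(1+O(k^{-5}))\rho+O_*\bigl((\kappa')^{-d}\bigr).$$
As $N=k^4$, this proves Proposition 2. ∎

## 4. Combining the scales

### 4.1 Portals

A *label* of level $j\ge1$ is a point $a\in\eta_j\mathbb Z^n$ with $|a|\le1+\eta_j$. A *$j$-portal* is a pair $(X,a)$ consisting of a site in $L_j$ and a label.

For each $s\in\eta_j\mathbb Z^n$ with $|s-a|\le3\eta_j$, join $(X,a)$ to $(X+f,a)$ by an edge with vector $f=(\ell_j,\ell_js,w)$. Here $w$ is $\ell_jF(s)$ rounded up to a multiple of $\varepsilon_j$. Call this network $\mathcal P_j$.

Its excesses lie in $[0,\kappa_j]$, so its deficit is zero. Its degrees are $2\cdot7^n$. Each slope in $\eta_j\mathbb Z^n$ has at most one edge vector, with load at most $7^n$. So $\mathcal P_j$ is a $(j,O(\kappa_j^{-d}))$-network. It can follow segments in the following sense.

**(F)** Let $|z|\le1$, and let $a$ be a label with $|a-z|\le\eta_j$. Take a segment with ends on walls of level $j$ and slope within $\eta_j$ of $z$. Round each of its wall crossings to a nearest point of the grid $h_j\mathbb Z^n$ in that wall. The resulting steps have slopes within $2\eta_j$ of $z$. They therefore define a path in $\mathcal P_j$ with label $a$, each edge of which has $g_z\ge-O(\kappa_j)$. The phase at one end may be prescribed.

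### 4.2 The recursion

Fix $J\ge1$ and put $\mathcal N_J=\mathcal P_J$. For $j=J,\dots,2$, let $\mathcal N_{j-1}$ be the disjoint union of $\mathcal P_{j-1}$ and the compressed network $\mathcal N_j'$, together with the following *links*.

Let $v$ be a $j$-portal with label $a$, and let $X$ be its site after compression. Let $a'$ be a point of $\eta_{j-1}\mathbb Z^n$ nearest to $a$. It is a label of level $j-1$. Let $f=(\ell_{j-1},\ell_{j-1}a',w)$, where $w$ is $\ell_{j-1}F(a')+D\kappa_{j-1}$ rounded up to a multiple of $\varepsilon_{j-1}$. Add two edges with vector $f$:
$$(X-f,a')\longrightarrow v\longrightarrow(X+f,a').$$

**Lemma 5.** *The recursion is well defined, and $\mathcal N_1$ is a $(1,O_k(1))$-network with degrees $O_k(1)$. The constants do not depend on $J$.*

*Proof.* Given $(X,a')$, there are $O_k(1)$ possibilities for $a$, then for $s_v\in\eta_j\mathbb Z^n$, and then, by (b), for $o_v\in X-L_j$. These determine $v$. So only $O_k(1)$ portals produce a given $(X,a')$, and this count does not involve $\Delta$.

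A portal receives links only to the two adjacent levels. By (a), all degrees in all the $\mathcal N_j$ are therefore bounded by a single $\Delta=O_k(1)$. We use this $\Delta$ in Proposition 2.

Property (N1) is immediate for the links, and (N2) follows from (a). For (N3), a portion of a path inside $\mathcal N_j'$ has gain at most $D\kappa_{j-1}$. A link has gain at most $-D\kappa_{j-1}$, and an edge of $\mathcal P_{j-1}$ has gain at most zero. Any two portions inside $\mathcal N_j'$ are separated by a link, so (N3) follows.

The links add load $O_k(1)$ for each slope in $\eta_{j-1}\mathbb Z^n$. Thus $\mathcal N_j$ is a $(j,\rho_j)$-network, where $\rho_J=O(\kappa_J^{-d})$ and
$$\rho_{j-1}=\Bigl(1-\frac1{10N}\Bigr)\rho_j+O_k(\kappa_{j-1}^{-d}).$$
Hence
$$\rho_1\le O_k(1)\sum_{j\ge1}\Bigl(1-\frac{1}{10k^4}\Bigr)^{j-1}(1+k^{-5})^{dj}.$$
The series converges for large $k$. ∎

**Lemma 6.** *Let $x_1=(t_1,y_1)$ and $x_2=(t_2,y_2)$ satisfy $4\ell_1\le t_2-t_1<4\ell_{J+1}$ and $|y_2-y_1|\le t_2-t_1$. Then $\mathcal N_1$ contains a path of length at most $\|x_2-x_1\|+O_k(1)$ whose ends are within $O_k(1)$ of $x_1$ and $x_2$.*

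*Proof.* Let $z$ be the slope of the line $x_1x_2$. Distances to this line are measured at fixed time. Choose $j_0\le J$ with $4\ell_{j_0}\le t_2-t_1<4\ell_{j_0+1}$. For $j\le j_0$, let
$$t_j^-\in[t_1+\ell_j,\,t_1+2\ell_j),\qquad t_j^+\in(t_2-2\ell_j,\,t_2-\ell_j]$$
be multiples of $\ell_j$.

By downward induction we construct paths $\gamma_j$ in $\mathcal N_j$. The ends of $\gamma_j$ will be $j$-portals at times $t_j^\pm$, within $h_j$ of the line, with labels within $\eta_j$ of $z$. For $j=j_0$, apply (F) to the line. The path has at most $4R$ edges, so $g_z(\gamma_{j_0})\ge-O_k(\kappa_{j_0})$.

Suppose that $\gamma_j$ has been constructed and $j\ge2$. By (c), it gives a path in $\mathcal N_j'$ with the same end vertices. By (N2) and (5), the gain changes by $O(W\kappa_j)$. Extend this path by a link at each end, which costs a further $O(D\kappa_{j-1})$. The new ends are $(j-1)$-portals with labels within $\eta_{j-1}$ of $z$. By (b), they lie within $O(Mh_j)$ of the line.

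Join the new ends by segments to the points of the line at times $t_{j-1}^-$ and $t_{j-1}^+$, respectively. Each segment has duration between $\ell_j/2$ and $3\ell_j$. Its slope is therefore within $O(M\eta_j)\le\eta_{j-1}$ of $z$. By (F), we can follow both segments in $\mathcal P_{j-1}$, using at most $6R$ edges. This gives $\gamma_{j-1}$, with
$$g_z(\gamma_{j-1})\ge g_z(\gamma_j)-O_k(\kappa_{j-1}).$$

Since $\sum\kappa_j<\infty$, we obtain $g_z(\gamma_1)\ge-O_k(1)$. The displacement of $\gamma_1$ is $x_2-x_1+O_k(1)$. So $g_z(\gamma_1)=\|x_2-x_1\|-\operatorname{length}(\gamma_1)+O_k(1)$, and the lemma follows. ∎

## 5. Proof of Theorem 1

Joining graphs for different cones of directions by expensive edges follows [BI]. Subdividing edges and moving the vertices to the lattice is similar to arguments in [BI] and [PT]. From now on, constants in $O(\cdot)$ may depend on $k$, but never on $J$.

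**Integer lengths.** Represent the phase of each vertex $v$ of $\mathcal N_1$ by $\theta(v)\in[0,1)$. Give an edge from $u$ to $v$ of length $w$ the *weight* $w+\theta(u)-\theta(v)$. This is an integer. It differs from the distance between the positions of $u$ and $v$ by at most $2D+1$, so it is positive and bounded.

The weight of a directed path differs from its length by less than 1. By (N3), it is at least the distance between the ends of the path minus $(D+1)$. All positions lie in $\mathbb Z^d$. By Lemma 5 and (N4), each position carries $O(1)$ vertices.

**All directions.** Carry out this construction $d$ times, once with each coordinate as time. Form an undirected weighted graph $H$ from the disjoint union of the $d$ networks and a copy of $\mathbb Z^d$. Add *auxiliary* edges between neighbouring points of $\mathbb Z^d$, and from each network vertex to its position. Give them a common integer weight that exceeds the norm of each coordinate vector by at least $D+3$. The degrees of $H$ are bounded by a constant $\Delta_H$.

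Every walk in $H$ splits into *runs*. A run is either a single auxiliary edge, or a maximal subwalk that follows network edges all forwards or all backwards.

Given $x,x'\in\mathbb Z^d$, apply Lemma 6 in a coordinate in which they differ most. If that difference is less than $4\ell_1$, use auxiliary edges instead. This shows that if all coordinates of $x-x'$ are less than $4\ell_{J+1}$ in absolute value, then
$$x,x'\text{ are joined by a walk with }O(1)\text{ runs and weight at most }\|x-x'\|+O(1).\tag{13}$$

Conversely, we claim that for all $x,x'\in\mathbb Z^d$,
$$\text{a walk from }x\text{ to }x'\text{ with }\nu\text{ runs has weight at least }\|x-x'\|+\nu-D-2.\tag{14}$$
Choose a linear functional $q$ of dual norm 1 with $q(x'-x)=\|x'-x\|$. Define the *profit* of a subwalk to be $q$ of its displacement, minus its weight. Every run has profit at most $D+1$, and every auxiliary edge has profit at most $-(D+3)$.

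There is $c_0>0$, depending only on the norm, such that for at least one choice of sign
$$\pm q(1,s)\le F(s)-c_0\qquad\text{for all }s\in\Omega .$$
Otherwise, by compactness, some functional of dual norm 1 would attain its norm at two distinct unit vectors. This would contradict strict convexity.

So in each of the $d$ networks, either all forward steps or all backward steps have profit at most $-c_0R+2D+1\le-(D+3)$. Of any two consecutive runs, one therefore has profit at most $-(D+3)$, and together they have profit at most $-2$. The total profit is at most $D+2-\nu$, which proves (14).

**Unit edges and degree 3.** Let $T\ge2\Delta_H$ be an integer. Replace each vertex $v$ of $H$ by a path $v^1,\dots,v^{\deg v}$. Attach the edges at $v$ to distinct vertices of this path: first the incoming network edges, then the outgoing ones, then the auxiliary ones. Orient the auxiliary edges arbitrarily. Replace an edge of weight $w$ from $u^i$ to $v^{i'}$ by a path of $Tw+i'-i$ unit edges. The resulting graph $G_J$ has maximum degree 3.

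Along a run, the corrections $i'-i$ telescope with the lengths travelled inside the vertex paths. So a run of weight $w$ becomes a path whose length is within $\Delta_H$ of $Tw$. A shortest path from $x^1$ to $(x')^1$ projects to a walk in $H$. Since $T\ge\Delta_H$, (14) gives
$$d_{G_J}\bigl(x^1,(x')^1\bigr)\ge T\bigl(\|x-x'\|-D-2\bigr).$$
In the range where (13) holds, it gives the upper bound $T\|x-x'\|+O(T)$.

**The vertex set.** Assign each vertex of $G_J$ to the position of the vertex of $H$, or of the tail of the edge of $H$, from which it arose. Each $x\in\mathbb Z^d$ receives $O(T)$ vertices, all within graph distance $O(T)$ of $x^1$.

Since $d\ge2$, we can fix $T$, independently of $J$, so that each $x$ receives at most $T^d$ vertices. The vertex $x^1$ has degree at most 2. Attach a pendant path to it so that $x$ receives exactly $T^d$ vertices, and identify these with the points of $Tx+\{0,\dots,T-1\}^d$.

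Now $G_J$ is a graph on $\mathbb Z^d$ of maximum degree 3. There are a constant $C$ and numbers $r_J\to\infty$ such that
$$d_{G_J}(x,y)\ge\|x-y\|-C\quad\text{for all }x,y,$$
$$d_{G_J}(x,y)\le\|x-y\|+C\quad\text{whenever }\|x-y\|\le r_J .$$

**The limit.** By the first inequality, adjacent vertices of $G_J$ are at norm distance at most $C+1$. Pass to a subsequence along which every pair of lattice points is eventually always adjacent or eventually never adjacent. Let $G$ be the limit graph. Its degrees are at most 3.

Fix $x$ and $y$. In $G$ and in every $G_J$, all paths from $x$ of length at most $\|x-y\|+C$ stay in one fixed finite set. On this set, $G_J$ eventually agrees with $G$ along the subsequence. Hence both inequalities hold for $G$. ∎

## 6. Remarks

The degree bound 3 is optimal, since a connected graph of maximum degree 2 is a path or a cycle. We have not tried to optimise $C$.

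Our construction does not give a planar graph, whereas that of [PT] does. Benjamini [B2] proved a logarithmic lower bound on the error for planar unit-edge graphs whose geodesics satisfy a natural order condition. Theorem 1 does not decide whether bounded error can be achieved by real weights on the square grid, as asked in [C+].

## References

[B1] I. Benjamini, *Euclidean vs. graph metric*, in: Erdős Centennial, Springer, 2013.

[B2] I. Benjamini, *Euclidean vs graph metric: the fixed-source problem*, arXiv:2606.13271 (2026).

[BI] D. Burago and S. Ivanov, *Uniform approximation of metrics by graphs*, Proc. Amer. Math. Soc. 143 (2015), 1241–1256.

[C+] Z. Cai, K. Chen, S. Du, A. Filtser, S. Pettie and D. Skora, *The squishy grid problem*, Proc. SoCG 2026; arXiv:2507.23105.

[PPS] J. Pach, R. Pollack and J. Spencer, *Graph distance and Euclidean distance on the grid*, in: Topics in Combinatorics and Graph Theory, Physica-Verlag, 1990.

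[PT] J. Pach and G. Tardos, *Cutting a convex body into fat parts and approximating Euclidean distance by graph distances*, arXiv:2609.20702 (2026).

[RS] C. Radin and L. Sadun, *The isoperimetric problem for pinwheel tilings*, Comm. Math. Phys. 177 (1996), 255–263.

[T] I. Tsokanos, *Danzer's problem, effective constructions of dense forests and digital sequences*, arXiv preprint, November 2021.
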